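\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{itheorem}{Theorem}
\newtheorem{iproposition}[itheorem]{Proposition}
\newtheorem{iquestion}[itheorem]{Question}
\theoremstyle{definition}
\newtheorem{idefinition}[itheorem]{Definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\bR}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}

\title{Extendable contractions, Hilbert spaces and $L^1$-preduals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two Banach spaces $E$ and $F$ form a {\it Kirszbraun pair} if every contraction from a subset of $E$ into $F$ extends to a contraction on $E$. We prove that when $\dim E\ge2$ this forces $E$ to be a Hilbert space or $F^*$ to be an $L^1$-space. We also list all Kirszbraun pairs with reflexive target, and show that $(X,X)$ is a Kirszbraun pair only if $X$ is a Hilbert space or injective. This settles questions going back to B. Gr\"unbaum, R. Hirschfeld and S. Sch\"onbeck.

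The proofs turn the extension property into a relation between the supporting hyperplanes of the two unit balls, and then study that relation in a plane. No smoothness, strict convexity or separability is assumed.
\end{abstract}

\section*{Introduction}

This paper concerns the converse of Kirszbraun's extension theorem. All Banach spaces are real and non-zero, all balls are closed, and a {\it contraction} is a $1$-Lipschitz map, not necessarily linear.

\begin{idefinition}
Banach spaces $E$ and $F$ form a {\it Kirszbraun pair} if every contraction $S\to F$, $S\subseteq E$, extends to a contraction $E\to F$. They form a {\it finite Kirszbraun pair} if every contraction $S\to F$ with $S\subset E$ finite extends to a contraction on $S\cup\{x\}$, for each $x\in E$.
\end{idefinition}

Pairs of Hilbert spaces are Kirszbraun pairs \cite{kir,val}. A second source of examples has to do with the target alone.

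\begin{idefinition}
A Banach space $F$ is {\it injective} if every family of pairwise intersecting balls in $F$ has a common point. It is an {\it $L^1$-predual} if $F^*$ is isometric to some $L^1(\mu)$.
\end{idefinition}

The first notion agrees with the usual one defined by norm-preserving extension of operators \cite{nac}, and $(E,F)$ is a Kirszbraun pair whenever $F$ is injective \cite{ap}. The same holds whenever $\dim E=1$. Hirschfeld \cite{hir} asked whether reflexivity of $F$ is enough. Sch\"onbeck showed that it is not. His results, with an earlier one of Gr\"unbaum, are the closest converses known to us; see also \cite{dfk}, \cite{ww} and \cite[Chapter 2]{bl}.

\begin{iproposition}[\cite{gru,sch1,sch2}]\label{pr.known}
\leavevmode
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item If $(E,F)$ is a Kirszbraun pair, both spaces have dimension $\ge2$ and $F$ is strictly convex, then both are Hilbert spaces.
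\item If $(X,X)$ is a Kirszbraun pair and $X$ is two-dimensional, or more generally a separable dual space, then $X$ is a Hilbert space or isometric to some $\ell_\infty^n$.
\end{enumerate}
\end{iproposition}

Strict convexity of the target excludes the injective examples of dimension $\ge 2$, so part (i) leaves the following open.

\begin{iquestion}\label{qu.pairs}
Are there Kirszbraun pairs $(E,F)$, $\dim E\ge2$, that are explained neither by an inner product on $E$ nor by intersection properties of the balls of $F$? Which pairs occur in Hirschfeld's setting of a reflexive target?
\end{iquestion}

Our first main result answers the first half in the negative, for arbitrary targets.

\begin{itheorem}\label{th.main}
Let $E$ be a Banach space that is not a Hilbert space. Then $(E,F)$ is a finite Kirszbraun pair if and only if $F$ is an $L^1$-predual.
\end{itheorem}

The second half has an explicit answer.

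\begin{itheorem}\label{th.refl}
Let $\dim E\ge2$ and let $F$ be reflexive. Then $(E,F)$ is a Kirszbraun pair if and only if either $F$ is isometric to some $\ell_\infty^n$, or $E$ is a Hilbert space and $F$ is isometric to an $\ell_\infty$-sum of finitely many Hilbert spaces.
\end{itheorem}

Part (ii) of Proposition \ref{pr.known} leads to the question considered in \cite{sch1,dfk}.

\begin{iquestion}\label{qu.self}
If $(X,X)$ is a Kirszbraun pair, must $X$ be a Hilbert space or injective?
\end{iquestion}

\begin{itheorem}\label{th.self}
Question \ref{qu.self} has a positive answer for every Banach space $X$.
\end{itheorem}

To our knowledge both questions were open. The historical account above is from memory and may be incomplete; Proposition \ref{pr.known} is not used in any proof. We do not classify all targets of a Hilbert space: see the hypothesis of Theorem \ref{th.hilb}. Nor do we decide which $L^1$-preduals allow extension from infinite subsets of a given $E$, a matter that depends on $E$ even for $C(K)$ targets \cite{kal}.

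We close with some comments on the method. Balls with centers $y_i$ and radii $r_i$ meet exactly when one translation carries each $y_i$ into the ball of radius $r_i$ about the origin. The Kirszbraun property is thus a condition on translating configurations into convex sets, as is the parkability studied by Chirvasitu \cite{chi}, and our argument has some parallels with that paper. There the hypothesis is tested on configurations whose motion is pinned by supporting hyperplanes. This yields a relation between supporting directions, which is reversed using the surjectivity of an odd map and then examined in planar sections until an inner product appears.

Here the pinning is done by very distant balls (Proposition \ref{pr.pin}), and the odd map is a function on a circle (Lemma \ref{le.odd}). The planar step rests on an area computation of the kind Nordlander \cite{nor} used for the modulus of convexity. No theorem of \cite{chi} is needed. The central outcome is

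\begin{iproposition}\label{pr.central}
Let $(E,F)$ be a finite Kirszbraun pair with $E$ not a Hilbert space. Let $K$ and $L$ be proper weak$^*$-closed faces of the unit ball of $F^*$ such that $K$ and $-L$ are disjoint. Then there are unit vectors of $F$ that are arbitrarily close to $1$ uniformly on $K\cup L$.
\end{iproposition}

Conditions of this type on disjoint faces were linked to intersections of three balls by Hanner \cite{han} and Lima \cite{lim}. A further use of Proposition \ref{pr.pin} takes us to four balls, where a theorem of Lindenstrauss applies.

\section{Preliminaries}

\subsection{Convex geometry}

We write $B_F$ for the unit ball of $F$, $B^*$ for that of $F^*$, and $\cE$ for the set of extreme points of $B^*$. A {\it face} is a non-empty proper weak$^*$-closed face of $B^*$. Examples are the singletons $\{f\}$, $f\in\cE$, and the sets
\[
\partial v=\{f\in B^*\ |\ f(v)=\|v\|\},\qquad 0\neq v\in F.
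\]
For a non-empty weak$^*$-compact set $K\subseteq B^*$ and $w\in F$ put
\[
K(w)=\min_{f\in K}f(w).
\]
This function of $w$ is positively homogeneous, superadditive and $1$-Lipschitz. A face $K$ is disjoint from $(1-\eta)B^*$ for $0<\eta<1$, so by separation $K(w)>1-\eta$ for some $w\in B_F$. The usual formula for directional derivatives of a norm reads
\begin{equation}\label{eq.der}
\|v-\tau w\|=\|v\|-\tau\,(\partial v)(w)+o(\tau),\qquad \tau\downarrow0 .
\end{equation}

The next lemma says that a face can be imitated by a ball on any finite set. It is a variant of Herv\'e's criterion for extreme points, and is related to Walsh's description of the Busemann points of a normed space \cite{wal}.

\begin{lemma}\label{le.face}
Let $K$ be a face, $y_1,\dots,y_m\in F$ and $\eps>0$. There are $p\in F$ and $r\in\bR$ with
\[
K(p)\ge r-\eps\quad\text{and}\quad \|p-y_j\|\le r-K(y_j)\ \text{ for all } j .
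\]
\end{lemma}
\begin{proof}
Give $F^*$ its weak$^*$ topology. Let $D\subset F^*\times\bR$ be the convex hull of the $m$ compact convex sets $\{(f,f(y_j)-K(y_j))\ |\ f\in B^*\}$; it is compact. Since $K$ is a face, the points of $D$ lying over $K$ have non-negative last coordinate. Hence $D$ misses the closed convex set $C=K\times(-\infty,-\eps]$.

Choose $p\in F$ and $b,r\in\bR$ so that $f(p)-b\tau$ is at most $r$ for $(f,\tau)\in D$ and greater than $r$ on $C$. Letting $\tau\to-\infty$ gives $b\ge0$. Also $b\ne0$, because both sets have points over $K$. After rescaling $b=1$, and the two inequalities are the required ones.
\end{proof}

\begin{definition}
A {\it frame} of a two-dimensional normed space $P$ is a pair $(u,z)\in P\times P^*$ with $\|u\|=\|z\|=z(u)=1$.
\end{definition}

The frames form a compact set that maps onto the unit circle of $P$ with connected fibers, so it is connected. We also use Straszewicz's theorem that in finite dimensions the exposed points of a compact convex set are dense in its extreme points, and the density of smooth strictly convex norms among all norms on the plane \cite{schn}.

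\subsection{Banach and Hilbert spaces}

By the Jordan--von Neumann theorem, a Banach space that is not a Hilbert space contains a non-Euclidean plane $P$; then $P^*$ is non-Euclidean too. The tool for recognizing $L^1$-preduals is \cite[Theorems 4.1 and 6.1]{lin}:

\begin{theorem}\label{th.lin}
The following conditions on a Banach space $F$ are equivalent.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item Any four pairwise intersecting balls in $F$ have a common point.
\item Any finitely many pairwise intersecting balls in $F$ have a common point.
\item $F$ is an $L^1$-predual.
\end{enumerate}
\end{theorem}

We need Ekeland's principle \cite{eke} in the following form.

\begin{theorem}\label{th.eke}
If $\varphi:F\to\bR$ is continuous and bounded below and $\gamma>0$, there is $y\in F$ with $\varphi(y')\ge\varphi(y)-\gamma\|y'-y\|$ for all $y'\in F$.
\end{theorem}

Finally, we use Goldstine's theorem, the identity $\|y\|=\sup_{f\in\cE}f(y)$, and Choquet's lemma: the weak$^*$-open slices of $B^*$ containing $f\in\cE$ form a base of weak$^*$ neighborhoods of $f$ in $B^*$. See \cite{fhh} for all three.

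\section{Distant balls and supporting hyperplanes}

This section develops the common tools. Throughout, $(E,F)$ is a finite Kirszbraun pair and $P\subseteq E$ is a two-dimensional subspace. We begin by replacing balls with half-spaces in the extension property.

\begin{proposition}\label{pr.pin}
Let $(u_1,z_1),\dots,(u_n,z_n)$ be frames of $P$ and $K_1,\dots,K_n$ faces. Let $T:S\to F$ be a contraction on a finite set $S\subset P$, with $0\in S$ and $T0=0$. Assume:
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item there are numbers $c_{ij}>z_i(u_j)$, $i<j$, such that for each $j$ and each $\eta>0$ some $w\in B_F$ satisfies $K_j(w)>1-\eta$ and $K_i(w)>c_{ij}-\eta$ for all $i<j$;
\item $K_i(Ts)\ge z_i(s)$ for all $i$ and all $s\in S$.
\end{enumerate}
Then for all $x\in P$ and $\eps>0$ there is $y\in F$ with
\[
\|y-Ts\|\le\|x-s\|\quad(s\in S),\qquad K_i(y)\ge z_i(x)-\eps\quad(1\le i\le n).
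\]
If $S=\{0\}$, then $K_n$ may be any non-empty weak$^*$-compact subset of $B^*$.
\end{proposition}
\begin{proof}
For $j=n,n-1,\dots,1$ in turn we add a point $x_j=x+R_ju_j$, $R_j>0$, to the domain of $T$. After step $j$ the map $T$ will still be a contraction, (b) will hold on the enlarged domain for all $i<j$, and
\begin{equation}\label{eq.pin}
K_j(Tx_j)\ge z_j(x_j)-\eps .
\end{equation}

At step $j$, Lemma \ref{le.face} and (b) give $p$ and $r$ such that $K_j(p)\ge r-\eps/2$ and $\|p-Ts\|\le r-z_j(s)$ for all $s$ in the current domain. If that domain is $\{0\}$ we can take $p=0$ and $r=0$ whether or not $K_j$ is a face; this accounts for the last sentence of the statement.

Let $t>0$ be large, take $w$ from (a) with $\eta=\eps/(2t)$, and set
\[
R_j=r+t-z_j(x),\qquad Tx_j=p+tw .
\]
Then $z_j(x_j)=r+t$, so (\ref{eq.pin}) holds. For $s$ in the current domain,
\[
\|Tx_j-Ts\|\le r+t-z_j(s)=z_j(x_j-s)\le\|x_j-s\| .
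\]
For $i<j$ we have $K_i(Tx_j)\ge tc_{ij}-\|p\|-\eps/2$, while $z_i(x_j)-tz_i(u_j)$ does not depend on $t$. Since $c_{ij}>z_i(u_j)$, a large $t$ ensures $K_i(Tx_j)\ge z_i(x_j)$. This completes the step.

Now extend $T$ to $x$ and let $y=Tx$. As $\|y-Tx_j\|\le R_j$, (\ref{eq.pin}) gives $K_j(y)\ge z_j(x_j)-R_j-\eps=z_j(x)-\eps$.
\end{proof}

When $S$ is not mentioned we take $S=\{0\}$, so that (b) is automatic and $\|y\|\le\|x\|$.

The hypothesis (a) involves $z_i(u_j)$ for $i<j$, whereas for $x=u_i$ the conclusion involves $z_j(u_i)$. The next lemma supplies frames for which this reversal loses nothing.

\begin{lemma}\label{le.odd}
For each $\alpha\in(-1,1)$ there are frames $(u,z)$ and $(u',z')$ of $P$ with $z(u')\le\alpha\le z'(u)$ and with $z$ an extreme point of $B_{P^*}$.
\end{lemma}
\begin{proof}
Fix a frame $(u,z)$. The function $(u',z')\mapsto\frac12(z(u')+z'(u))$ on the connected set of frames is continuous, odd, and takes the value $1$. It therefore takes the value $\alpha$. Exchanging the two frames if necessary, we get $z(u')\le\alpha\le z'(u)$. Finally, replace $z$ by an endpoint of the possibly degenerate segment $\{\zeta\in B_{P^*}\ |\ \zeta(u)=1\}$ at which $\zeta(u')$ is smallest.
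\end{proof}

We also need to compare an arbitrary normed plane $Z$ with the Euclidean one. A {\it triple} of $Z$ consists of unit vectors $p,q\in Z$ and a unit functional $\ell$ with $\ell(p)=1$. Its {\it level} is $\ell(q)$. For $a\in(-1,1)$ and $s>0$ put
\[
R(a,s)=\sqrt{1+2as+s^2},
\]
which is the value of $\|p+sq\|$ for a Euclidean triple of level $a$.

\begin{lemma}\label{le.area}
Let $Z$ be a normed plane and $a\in(-1,1)$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item For every $s>0$ there is a triple with $\ell(q)\ge a$ and $\|p+sq\|=R(a,s)$.
\item If $Z$ is not Euclidean, there are $s>0$ and a triple with $\ell(q)<a$ and $\|p+sq\|>R(a,s)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix an area form $\wedge$ on $Z$. Suppose first that the norm is $C^\infty$ off the origin and strictly convex, and let $R=R(a,s)$.

As $q$ moves counterclockwise along the unit circle from $p$ to $-p$, the number $\|p+sq\|$ goes from $1+s$ to $|1-s|$. Its derivative does not vanish in between, since vanishing would make $p+sq$ parallel to $q$. So there is a unique such $q=q(p)$ with $\|p+sq\|=R$, and it depends smoothly on $p$.

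When $p$ goes once around the unit circle, $q$ and $x=p+sq$ stay to the left of the line $\bR p$. Each of them therefore winds once around its own circle. With $A=\oint p\wedge dp$ we get $\oint q\wedge dq=A$ and $\oint x\wedge dx=R^2A$. Integration by parts gives $\oint p\wedge dq=\oint q\wedge dp$, whence
\[
R^2A=(1+s^2)A+2s\oint q\wedge dp .
\]
Let $\ell$ be the norming functional of $p$. The vector $q-\ell(q)p$ is tangent to the circle at $p$, so $q\wedge dp=\ell(q)\,p\wedge dp$. Thus
\begin{equation}\label{eq.mean}
\frac1A\oint \ell(q)\;p\wedge dp=a .
\end{equation}
The measure $p\wedge dp$ is positive. This proves (1) for such norms, and the general case follows by approximation and compactness.

Suppose now that the conclusion of (2) fails for $Z$, and fix $s>0$. For large $k$ choose a smooth strictly convex norm $\|\cdot\|_k$ within a factor $1+1/k$ of the given one. Choose it so close that every $\|\cdot\|_k$-triple with $\|p+sq\|_k=R(a+1/k,s)$ has level at least $a-1/k$. This is possible: otherwise a limit of such triples would be a triple of $Z$ with level less than $a$ and $\|p+sq\|>R(a,s)$.

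Apply the construction above to $\|\cdot\|_k$ and $a+1/k$, and regard the level as a function $\alpha_k$ of the polar angle $\phi$ of $p$. By (\ref{eq.mean}) the non-negative function $\alpha_k-a+1/k$ has mean $2/k$, with respect to a probability density in $\phi$ that is bounded below uniformly in $k$. Hence $\alpha_k\to a$ almost everywhere along a subsequence.

All but countably many unit vectors $p\in Z$ have a unique norming functional $\ell$. For such $p$ there is exactly one unit vector $\sigma(p)$ to the left of $\bR p$ with $\ell(\sigma(p))=a$, because $ap$ is an interior point of the ball. Passing to the limit, we obtain
\[
\|p+s\sigma(p)\|^2=1+2as+s^2
\]
for almost every $p$. Since $\sigma$ does not depend on $s$, for almost every $p$ this holds for all rational $s>0$, and then for all $s>0$.

So $\|\cdot\|^2$ agrees with a quadratic form on the cone spanned by $p$ and $\sigma(p)$. The openings of these cones are bounded below, as $\|p-\sigma(p)\|\ge1-a$, and hence their interiors cover $Z\setminus\{0\}$. Quadratic forms that agree on an open set are equal. By connectedness, $Z$ is Euclidean.
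\end{proof}

\section{Non-Hilbert domains and $L^1$-preduals}

Our aim here is Theorem \ref{th.main}. If $F$ is an $L^1$-predual and $T:S\to F$ is a contraction on a finite set, the balls $B(Ts,\|x-s\|)$ meet pairwise. By Theorem \ref{th.lin} they have a common point, which serves as $Tx$. What remains is the following.

\begin{theorem}\label{th.four}
If $(E,F)$ is a finite Kirszbraun pair and $E$ is not a Hilbert space, then any four pairwise intersecting balls in $F$ have a common point.
\end{theorem}

Assume these hypotheses for the rest of the section, and fix a non-Euclidean plane $P\subseteq E$. For faces $K$ and $L$ define
\[
c(K,L)=\lim_{\eta\downarrow0}\ \sup\{L(w)\ |\ w\in B_F,\ K(w)>1-\eta\}\in[-1,1].
\]
This number behaves like the cosine of an angle.

\begin{lemma}\label{le.triangle}
Let $w\in B_F$ satisfy $K(w)\ge\cos\alpha$ and $L(w)\ge\cos\beta$, where $\alpha,\beta\ge0$ and $\alpha+\beta<\pi$. Then $c(K,L)\ge\cos(\alpha+\beta)$.
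\end{lemma}
\begin{proof}
By increasing the angles slightly and passing to the limit, we may assume $\alpha,\beta>0$. Let $t=\sin(\alpha+\beta)/\sin\beta$. Apply Lemma \ref{le.area}(1) to $P$ with $a=-\cos\alpha$ and $s=t$, and write the resulting triple as $p=u$, $q=-u'$, $\ell=z$. Then $(u,z)$ is a frame, $\|u'\|=1$, and
\[
z(u')\le\cos\alpha,\qquad \|u-tu'\|=\sqrt{1-2t\cos\alpha+t^2}=\frac{\sin\alpha}{\sin\beta}.
\]
Use Proposition \ref{pr.pin} with the single frame $(u,z)$, the face $K$, the set $S=\{0,tu'\}$, the value $T(tu')=tw$, and $x=u$. For each $\eps>0$ it gives $y\in B_F$ with $K(y)\ge1-\eps$ and $\|y-tw\|\le\|u-tu'\|$. Consequently
\[
L(y)\ge t\cos\beta-\frac{\sin\alpha}{\sin\beta}=\cos(\alpha+\beta).\qedhere
\]
\end{proof}

Since $P$ is not Euclidean, there is no room for intermediate angles.

\begin{proposition}\label{pr.pair}
If $K$ and $L$ are faces and $K(w)+L(w)>0$ for some $w\in F$, then $c(K,L)=1$.
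\end{proposition}
\begin{proof}
We may assume $w\in B_F$. Then $\arccos K(w)+\arccos L(w)<\pi$, so $a=c(K,L)>-1$ by Lemma \ref{le.triangle}. Suppose that $a=\cos\theta$ with $0<\theta<\pi$.

Lemma \ref{le.area}(2), applied to $P^*$, gives $s>0$ and frames $(u_1,z_1)$, $(u_2,z_2)$ with
\[
z_1(u_2)<a,\qquad \|z_2+sz_1\|>R(a,s).
\]
Condition (a) of Proposition \ref{pr.pin} holds for $K_1=L$, $K_2=K$ and $c_{12}=a$. Take for $x$ a unit vector norming $z_2+sz_1$. For small $\eps$ we obtain $y\in B_F$ with
\begin{equation}\label{eq.gain}
K(y)+sL(y)>R(a,s).
\end{equation}
Write $K(y)=\cos\alpha$ and $L(y)=\cos\beta$ with $\alpha,\beta\in[0,\pi]$. If $\alpha+\beta\ge\theta$, decrease them to $\alpha',\beta'\ge0$ with $\alpha'+\beta'=\theta$. Choose Euclidean unit vectors $e_1,e_2$ at angle $\theta$, and a unit vector $e$ between them at angles $\alpha'$ and $\beta'$. Then
\[
K(y)+sL(y)\le\langle e_1+se_2,e\rangle\le R(a,s),
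\]
contrary to (\ref{eq.gain}). Hence $\alpha+\beta<\theta$, and Lemma \ref{le.triangle} gives $c(K,L)>a$, which is absurd.
\end{proof}

Proposition \ref{pr.central} follows, because the disjoint weak$^*$-compact convex sets $K$ and $-L$ are strictly separated by some $w\in F$. We now pass from two faces to four.

\begin{lemma}\label{le.four}
Let $K_1,\dots,K_4$ be faces, not necessarily distinct, with $c(K_i,K_j)=1$ for all $i,j$. There is $w\in B_F$ with $K_i(w)>1/10$ for all $i$.
\end{lemma}
\begin{proof}
{\bf Claim: for each $\eta>0$ there is $y\in B_F$ with $K_1(y),K_2(y)>1-\eta$ and $K_3(y)>-\frac12-\eta$.}

Granting this, apply it to each of the four cyclic shifts of the indices, and let $w$ be the average of the four vectors obtained. Each $K_i(w)$ is at least $\frac14(1+1-\frac12-1-3\eta)$, which exceeds $1/10$ for small $\eta$.

To prove the claim, take frames $(u,z)$ and $(u_3,z_3)$ from Lemma \ref{le.odd}, with $z$ extreme and $z(u_3)\le-\frac12\le z_3(u)$. Choose an exposed point $z_2$ of $B_{P^*}$ close to $z$, and a unit vector $u_2$ exposing it. Then choose a frame $(u_1,z_1)$ with $z_1\ne z_2$ also close to $z$. In this way we can arrange
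\[
z_1(u_2)<1,\qquad z_i(u_3)<0,\qquad z_i(u)>1-\eta/2\qquad(i=1,2).
\]

Condition (a) of Proposition \ref{pr.pin} holds for $K_1,K_2,K_3$, with $c_{12}=1$ and $c_{13}=c_{23}=0$. For $j=2$ this is the assumption $c(K_2,K_1)=1$. For $j=3$, average a vector of $B_F$ that is nearly $1$ on $K_3\cup K_1$ with one that is nearly $1$ on $K_3\cup K_2$. The proposition, with $x=u$ and $\eps=\eta/2$, now gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.four}]
Let the balls be $B(y_i,r_i)$, so that $\|y_i-y_j\|\le r_i+r_j$. Apply Theorem \ref{th.eke} with $\gamma=1/20$ to
\[
\varphi(y)=\max_i\,(\|y-y_i\|-r_i),
\]
and suppose that the resulting point $y$ has $\delta=\varphi(y)>0$. For the indices $i$ attaining the maximum put $v_i=y_i-y$ and $K_i=\partial v_i$. For two such indices and $f\in K_i$,
\[
f(v_i+v_j)=2\|v_i\|-f(y_i-y_j)\ge 2\|v_i\|-r_i-r_j .
\]
Adding the corresponding estimate for $K_j$ gives $K_i(v_i+v_j)+K_j(v_i+v_j)\ge4\delta>0$. By Proposition \ref{pr.pair}, $c(K_i,K_j)=1$.

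Lemma \ref{le.four} provides $w\in B_F$ with $K_i(w)>1/10$ for all these indices. By (\ref{eq.der}), $\varphi(y+\tau w)\le\varphi(y)-\tau/10$ for small $\tau>0$, contradicting the choice of $y$. So $\varphi(y)\le0$, and $y$ lies in all four balls.
\end{proof}

Together with Theorem \ref{th.lin}, this proves Theorem \ref{th.main}.

\section{Hilbert domains and sums of Hilbert spaces}

We turn to Theorem \ref{th.refl}, for which we prove somewhat more. Recall that $F^*$ has the {\it Krein--Milman property} if each of its non-empty closed bounded convex subsets is the norm-closed convex hull of its extreme points. This is the case when $F$ is reflexive.

\begin{theorem}\label{th.hilb}
Let $(E,F)$ be a finite Kirszbraun pair, where $E$ is a Hilbert space of dimension $\ge2$ and $F^*$ has the Krein--Milman property. Then $F^*$ is isometric to an $\ell_1$-sum of Hilbert spaces.
\end{theorem}

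Assume these hypotheses, and fix a Euclidean plane $P\subseteq E$ with norm $|\cdot|$. For a unit vector $h\in F^*$ let
\[
N(h)=\{w\in B_{F^{**}}\ |\ h(w)=1\},
\]
where we write $h(w)$ for the pairing of $F^*$ with $F^{**}$. The right derivative of $s\mapsto\|h+sg\|$ at $0$ is the maximum of $g$ on $N(h)$. Proposition \ref{pr.pin} takes the following form.

\begin{corollary}\label{cor.eucl}
Let $f_1,\dots,f_{n-1}\in\cE$, let $f_n\in F^*$ be a unit vector, and let $e_1,\dots,e_n\in P$ be unit vectors. Suppose that for each $j$ some $w_j\in N(f_j)$ has $f_i(w_j)>\langle e_i,e_j\rangle$ for all $i<j$. Then for each unit vector $x\in P$ there is $y\in B_{F^{**}}$ with $f_i(y)\ge\langle e_i,x\rangle$ for all $i$. In particular
\[
\Big\|\sum\lambda_if_i\Big\|\ge\Big|\sum\lambda_ie_i\Big|\qquad\text{for all }\lambda_i\ge0 .
\]
\end{corollary}
\begin{proof}
Take $K_i=\{f_i\}$ and $c_{ij}=f_i(w_j)$. Goldstine's theorem gives condition (a). Let $y$ be a weak$^*$ cluster point, as $\eps\to0$, of the vectors supplied by Proposition \ref{pr.pin}.
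\end{proof}

\begin{lemma}\label{le.convex}
Let $f\in\cE$ and $h\in F^*$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item The function $\psi(s)=\|h+sf\|^2-s^2$ is convex on $\bR$.
\item If $h$ has the constant value $c$ on $N(f)$, then $\|h+sf\|^2=\|h\|^2+2cs+s^2$ for all $s$.
\item If $g\in\cE$ and $g\ne\pm f$, there is $a(f,g)\in(-1,1]$ with $\|sf+tg\|^2=s^2+t^2+2a(f,g)st$ for all $s,t\ge0$.
\end{enumerate}
\end{lemma}
\begin{proof}
{\bf (1)} Suppose first that $\|h\|=1$, and let $w\in N(h)$. Then
\[
\|h+sf\|^2\ge1+2sf(w)+s^2
\]
for $s\ge0$. If $f(w)=-1$ this is the triangle inequality. Otherwise apply Corollary \ref{cor.eucl} to $f,h$ and let $\langle e_1,e_2\rangle$ increase to $f(w)$. Replacing $f$ by $-f$ gives the same inequality for $s\le0$. By homogeneity, $\psi$ has a supporting line at $0$ for every $h\ne0$, and trivially so for $h=0$. Replacing $h$ by $h+s_0f$, we see that it has one at every $s_0$.

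{\bf (2)} The norm has the two-sided derivative $c$ at $f$ in the direction $h$. Hence $\psi(s)=2cs+o(s)$ as $s\to\pm\infty$. A convex function with equal slopes at the two ends is affine.

{\bf (3)} The function $\|sf+tg\|^2-s^2-t^2$ is convex in each variable and vanishes on both axes. Its quotient by $st$ is therefore non-decreasing in each of $s,t>0$. That quotient is homogeneous of degree $0$, so it is constant. The range of $a(f,g)$ comes from $0<\|f+g\|\le2$.
\end{proof}

The next step shows that a curved arc between two extreme points consists of extreme points.

\begin{lemma}\label{le.arc}
If $a(f,g)<1$, then the span of $f$ and $g$ is Euclidean and all its unit vectors belong to $\cE$.
\end{lemma}
\begin{proof}
Put $a=a(f,g)$ and choose unit vectors $e_f,e_g\in P$ with $\langle e_f,e_g\rangle=a$. Let $h=sf+tg$ be a unit vector with $s,t>0$, and put $e_h=se_f+te_g$.

Consider the map $\pi=(f,g):F^{**}\to\bR^2$ and the convex body $Q=\pi(B_{F^{**}})$. Its support function is $(s',t')\mapsto\|s'f+t'g\|$. By Lemma \ref{le.convex}(3), the boundary of $Q$ contains the open elliptic arc
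\[
\Gamma=\{(\langle e_f,z\rangle,\langle e_g,z\rangle)\ |\ |z|=1,\ z\text{ strictly between }e_f\text{ and }e_g\},
\]
whose outer normals have positive coordinates. Moreover, $\pi$ maps $N(h)$ to the single point $q\in\Gamma$ corresponding to $z=e_h$.

The set of elements of $B^*$ that equal $1$ on all of $N(h)$ is a norm-closed extremal convex subset of $B^*$ containing $h$. By the Krein--Milman property it contains some $k\in\cE$. Note that $N(h)\subseteq N(k)$.

{\bf Claim: $\pi$ maps $N(k)$ to $q$.} Given the claim, $h$ has the constant value $1$ on $N(k)$. Lemma \ref{le.convex}(2) gives $\|h-k\|^2=0$, so $h=k\in\cE$. Since $f$ is constant on $N(h)$, the same lemma shows that the span of $f$ and $h$ is Euclidean. Then $a(f,-g)=-a<1$, and the argument applies to the remaining quadrants.

Suppose the claim fails. The convex set $\pi(N(k))$ then contains a segment starting at $q$. As $\Gamma$ is strictly convex, there is $v\in N(k)$ with $\pi(v)$ interior to $Q$ and as close to $q$ as we like. Moving from $\pi(v)$ in the direction $(1,1)$ we reach $\Gamma$. Hence there is a unit vector $z\in P$ with
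\[
f(v)<\langle e_f,z\rangle,\qquad g(v)<\langle e_g,z\rangle ,
\]
and since these inequalities are strict we can take $z\ne e_h$.

Let $e_g'$ be a unit vector near $e_g$ with $\langle e_f,e_g'\rangle<a$. Corollary \ref{cor.eucl} applies to the functionals $f,g,-k$ and the vectors $e_f,e_g',-z$: take for $w_2$ a point of $N(g)$ with $f(w_2)=a$, and take $w_3=-v$. Letting $e_g'\to e_g$ we find
\[
\|h-\lambda k\|\ge|e_h-\lambda z|\qquad(\lambda\ge0).
\]
Both sides equal $1$ at $\lambda=0$. The left side has right derivative $-1$ there, because $k=1$ on $N(h)$. The right side has derivative $-\langle e_h,z\rangle>-1$. This contradiction proves the claim.
\end{proof}

Call $f,g\in\cE$ {\it related} if $g=\pm f$ or their span is Euclidean. By Lemma \ref{le.arc}, unrelated points satisfy $a(f,g)=a(f,-g)=1$. So the continuous function $\|f+g\|^2+\|f-g\|^2$ equals $4$ on related pairs and $8$ on all others. Related points are joined, up to sign, by a norm-continuous path in $\cE$. It follows that being related is an equivalence relation. By Lemma \ref{le.arc} again, the scalar multiples of the members of one class form a linear subspace, whose norm comes from an inner product.

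\begin{lemma}\label{le.joint}
If $f_0,\dots,f_m\in\cE$ are pairwise unrelated, then $\bigcap_iN(f_i)\ne\emptyset$.
\end{lemma}
\begin{proof}
For $m=1$ this holds because $\|f_0+f_1\|=2$. Let $m\ge2$ and proceed by induction. For each $l$, let $1-\delta_l$ be the maximum of $f_l$ on $\bigcap_{i\ne l}N(f_i)$, attained at $v_l$. Renumber so that $\delta=\delta_m$ is the largest of the $\delta_l$, and suppose $\delta>0$.

The average $w_m$ of $v_0,\dots,v_{m-1}$ lies in $N(f_m)$, and $f_i(w_m)\ge1-\delta/m$ for $i<m$. Choose $\alpha$ with $1-\delta<\alpha<1-\delta/m$, unit vectors $x,e_m\in P$ with $\langle x,e_m\rangle=\alpha$, and distinct unit vectors $e_0,\dots,e_{m-1}$ close to $x$. Corollary \ref{cor.eucl} applies, with $w_j=v_m$ for $j<m$.

Letting $e_0,\dots,e_{m-1}\to x$ and taking a weak$^*$ cluster point, we obtain $y\in\bigcap_{i<m}N(f_i)$ with $f_m(y)\ge\alpha>1-\delta$. This contradicts the definition of $\delta_m$. Hence $\delta=0$.
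\end{proof}

\begin{proof}[Proof of Theorem \ref{th.hilb}]
Let $H_\gamma$ be the inner product spaces attached to the equivalence classes in $\cE$. By Lemma \ref{le.joint}, $\|\sum h_\gamma\|=\sum\|h_\gamma\|$ for finite sums with $h_\gamma\in H_\gamma$. These sums are dense in $F^*$ by the Krein--Milman property. So $F^*$ is the $\ell_1$-sum of the completions of the $H_\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.refl}]
The listed pairs are Kirszbraun pairs, since a map into an $\ell_\infty$-sum can be extended one coordinate at a time. Conversely, let $(E,F)$ be a Kirszbraun pair. If $E$ is not a Hilbert space, Theorem \ref{th.main} shows that $F^*$ is a reflexive $L^1$-space. It is therefore some $\ell_1^n$, and $F$ is $\ell_\infty^n$. If $E$ is a Hilbert space, Theorem \ref{th.hilb} applies. Reflexivity allows only finitely many summands, and we conclude by taking duals.
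\end{proof}

\section{Contractions of a space into itself}

When domain and target coincide, Theorem \ref{th.main} can be carried from finite families of balls to arbitrary ones. We restate Theorem \ref{th.self}.

\begin{theorem}\label{th.selfbis}
If $(X,X)$ is a Kirszbraun pair and $X$ is not a Hilbert space, then $X$ is injective.
\end{theorem}

Here $\cE$ is the set of extreme points of $B_{X^*}$, with its weak$^*$ topology. Call a family of balls {\it linked} if they meet pairwise. Call it {\it good} if, for every $\eps>0$, the balls have a common point after their radii are increased by $\eps$. The following iteration is as in \cite{ap}.

\begin{lemma}\label{le.exact}
Let $\kappa$ be an infinite cardinal such that every linked family of fewer than $\kappa$ balls is good. Then every such family has a common point.
\end{lemma}
\begin{proof}
If $y_k$ is within $2^{-k}$ of all the balls, adding $B(y_k,2^{-k})$ keeps the family linked. Choose $y_{k+1}$ within $2^{-k-1}$ of all balls of the enlarged family. The sequence $(y_k)$ is Cauchy, and its limit is a common point.
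\end{proof}

The next two lemmas show that a smallest counterexample would force $X$ to contain a large equilateral set. In both, $\kappa$ is infinite and every linked family of fewer than $\kappa$ balls has a common point.

\begin{lemma}\label{le.cells}
If some linked family of balls is not good, then $\cE$ contains $\kappa$ pairwise disjoint non-empty open sets.
\end{lemma}
\begin{proof}
Let the balls be $B(y_i,r_i)$, and let $\eps>0$ witness that the family is not good. After a translation, one of them is $B(0,r_0)$. The continuous functions $U_i(f)=f(y_i)+r_i$ on $\cE$ are then at least $-r_0$.

For each of the finitely many integer multiples $q$ of $\eps$ in $[-r_0,r_0+\eps]$, choose a maximal family $\cV_q$ of pairwise disjoint non-empty open subsets of $\cE$, each contained in one of the sets $\{U_i<q\}$. Suppose that every $\cV_q$ has fewer than $\kappa$ members. Pick a corresponding index $i$ for each member. The balls with these indices, together with $B(0,r_0)$, have a common point $y$.

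We have $f(y)<q$ on $\bigcup\cV_q$. By maximality and continuity, $f(y)\le q$ on every set $\{U_i<q\}$. Since also $f(y)\le r_0$, it follows that $f(y)\le U_i(f)+\eps$ for all $i$ and all $f\in\cE$. That is, $\|y-y_i\|\le r_i+\eps$ for all $i$, contrary to the choice of $\eps$.
\end{proof}

\begin{lemma}\label{le.equi}
If $\cE$ contains $\kappa$ pairwise disjoint non-empty open sets, then $B_X$ contains $\kappa$ points at mutual distance $2$.
\end{lemma}
\begin{proof}
By Zorn's lemma there is a maximal open set $O\subset\cE$ disjoint from $-O$, and $O\cup(-O)$ is dense. Replacing $O$ by $-O$ if necessary, $\kappa$ of the given sets meet $O$. Intersecting them with $O$ yields non-empty open sets $V_\alpha$, $\alpha<\kappa$, such that the sets $V_\alpha\cup(-V_\alpha)$ are pairwise disjoint.

By Choquet's lemma there are $p_\alpha\in X$ and $\tau_\alpha<\|p_\alpha\|$ with $f(p_\alpha)\le\tau_\alpha$ on $\cE\setminus V_\alpha$. After rescaling,
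\[
|f(p_\alpha)|\le\|p_\alpha\|-2\quad\text{for }f\in\cE\setminus(V_\alpha\cup(-V_\alpha)).
\]
In particular $\|p_\alpha\|\ge2$, and $\|p_\alpha\pm p_\beta\|\le\|p_\alpha\|+\|p_\beta\|-2$ for $\alpha\ne\beta$. So the balls $D_\alpha=B(p_\alpha,\|p_\alpha\|-1)$ meet $B_X$, and $D_\alpha$ meets both $D_\beta$ and $-D_\beta$ for $\alpha\ne\beta$.

For each $\alpha<\kappa$ we can therefore choose
\[
v_\alpha\in B_X\cap D_\alpha\cap\bigcap_{\beta<\alpha}(-D_\beta).
\]
For $\beta<\alpha$ we have $v_\beta\in D_\beta$ and $v_\alpha\in-D_\beta$, and these two balls are at distance $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.selfbis}]
By Lemma \ref{le.exact} it suffices to show that all linked families are good. If not, choose a counterexample $B(y_\alpha,r_\alpha)$, $\alpha<\kappa$, of least cardinality. By Theorems \ref{th.main} and \ref{th.lin}, $\kappa$ is infinite. Lemmas \ref{le.exact}, \ref{le.cells} and \ref{le.equi} provide points $v_\alpha\in B_X$, $\alpha<\kappa$, at mutual distance $2$.

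For $\alpha\ne\beta$, a functional norming $v_\alpha-v_\beta$ takes the values $1$ and $-1$ at these two points. Hence
\[
\|r_\alpha v_\alpha-r_\beta v_\beta\|=r_\alpha+r_\beta\ge\|y_\alpha-y_\beta\| .
\]
Thus $r_\alpha v_\alpha\mapsto y_\alpha$ is a well-defined contraction. The value at $0$ of any contractive extension lies in every $B(y_\alpha,r_\alpha)$, so the family was good after all.
\end{proof}

\end{document}
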